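# Uniqueness of symmetric structure over von Neumann algebras of type II

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the type II case of Pełczyński's problem on the uniqueness of symmetric structure. Let $E,F$ be separable symmetric function spaces, and let $\mathcal M,\mathcal N$ be both of type II$_1$ or both of type II$_\infty$. If $E(\mathcal M)$ and $F(\mathcal N)$ are isomorphic as Banach spaces, then $E=F$. No assumption on Boyd indices, convexity or hyperfiniteness is needed, and separability cannot be dropped. The proof extracts tensor multiplicators, in the sense of Astashkin, from an arbitrary complemented embedding.

## 1. Introduction

Scalars are complex, $\simeq$ denotes Banach space isomorphism, and $E=F$ means equality with equivalent norms. A symmetric function space $E$ and a semifinite von Neumann algebra $(\mathcal M,\tau)$ define the space $E(\mathcal M)$ with norm $\|\mu(x)\|_E$, where $\mu(x)$ is the singular value function. A symmetric sequence space $E$ similarly defines an ideal $C_E\subset B(\ell_2)$. We write $\mathcal R$ for the hyperfinite II$_1$ factor.

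In 1979 Pełczyński asked whether $C_E\simeq C_F$ forces $E=F$ for separable $E,F$ (see [1]). The best previous results on this question and its analogue for other algebras are the following.

* **Type I.** Arazy [1] obtained partial results. Guo and Huang [8] recently proved that $C_E\simeq C_F$ implies $E=F$. Their proof uses the shell decomposition of infinite matrices.
* **Type II.** Uniqueness has been established for surjective *isometries*, by Huang and Sukochev [11] and by Fang, Guo, Huang and Sukochev [7]. To my knowledge the isomorphic problem was open, even for $\mathcal R$.
* **Finite versus infinite algebras.** Haagerup, Rosenthal and Sukochev [10] showed that $C_p$, $1\le p<2$, does not embed in $L_p$ of a finite algebra. Huang, Sukochev and Zanin [12] answered the noncommutative Mityagin question by proving $E(\mathcal R)\simeq Z_E^2(\mathcal R\bar\otimes B(\ell_2))$ when $E$ and its Köthe dual have the Kruglov property. Here $\|f\|_{Z_E^2}\approx\|\mu(f)\chi_{(0,1)}\|_E+\|\mu(f)\chi_{(1,\infty)}\|_2$.
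* **Commutative algebras.** Here uniqueness fails [13]. For example, $L_p(0,\infty)\simeq (L_p\cap L_2)(0,\infty)$ for $2<p<\infty$.

Below, type II$_1$ algebras carry a faithful normal tracial state, and their function spaces live on $(0,1)$. Type II$_\infty$ algebras carry a faithful normal semifinite trace, and their function spaces live on $(0,\infty)$.

**Theorem A.** *Let $E,F$ be separable symmetric function spaces with $E(\mathcal M)\simeq F(\mathcal N)$.*

1. *If $\mathcal M,\mathcal N$ are both of type II$_1$, or both of type II$_\infty$, then $E=F$.*
2. *If $\mathcal M$ is of type II$_1$ and $\mathcal N$ is of type II$_\infty$, then $F=Z_E^2$.*

Part 2 shows that, among separable spaces, the space found in [12] is the only possible one.

Theorem A follows from a classification of complemented subspaces. For $F$ on $(0,\infty)$, let $F_0$ be its restriction to $(0,1)$. Let $F_d$ be the sequence space normed by $\|\sum_j x_j\chi_{(j-1,j)}\|_F$.

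**Theorem B.** *Let $F$ be a separable symmetric space on $(0,\infty)$, and let $(\mathcal N,\tau)$ be any semifinite von Neumann algebra.*

*(a) If $E$ is a separable symmetric space on $(0,1)$ and $E(\mathcal R)$ is isomorphic to a complemented subspace of $F(\mathcal N)$, then $E=L_2$ or $E=F_0$.*

*(b) If $E$ is a separable symmetric sequence space and $C_E$ is isomorphic to a complemented subspace of $F(\mathcal N)$, then $E=\ell_2$ or $E=F_d$. If $\tau(1)<\infty$, then $E=\ell_2$.*

For $\mathcal N=B(\ell_2)$, part (b) recovers the uniqueness theorem of [8]. Theorem A needs it for type II targets.

**Theorem C.** *There are nonseparable symmetric spaces $E\ne F$ on $(0,1)$, with the Fatou property, such that $E(\mathcal R)\simeq F(\mathcal R)$.*

**Method.** Astashkin [2] studies the multiplicator $M(E)$, the space of functions $a$ for which $x\mapsto x\otimes a$ is bounded on $E$. We use its two-space version. For decreasing $a\ge0$, averaging in the second variable gives
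$$\|x\otimes a\|_F\ \ge\ \Big(\int_0^1a\Big)\|x\|_F.\tag{1}$$
So a nonzero multiplicator from $E$ to $F$ forces $E\subset F$. We show that a complemented embedding produces approximate multiplicators, both for $(E,F)$ and for the duals. We then show that their mass cannot escape to scale $0$ or $\infty$.

Maps $x\mapsto x\otimes a$ also occur in Arazy's work [1]. The use of an optimal $L_1$ decomposition in §3 follows an idea of Cadilhac and Ricard [3, 4]. The comparison of a common row with orthogonal rows in §§5–6 is also used in [8].

## 2. Preliminaries

In §§2–6, $F$ and $\mathcal N$ are as in Theorem B, a prime on a space denotes its Köthe dual, and $G$ is $F$ or $F'$. Replacing $\mathcal N$ by $\mathcal N\bar\otimes L_\infty(0,1)$, we assume that $\mathcal N$ is atomless. The letter $C$ denotes absolute constants, and $\epsilon,\epsilon'$ with indices denote independent random signs.

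Put $\phi_G(t)=\|\chi_{(0,t)}\|_G$ and $K(t,z)=\int_0^t\mu(z)$. Write $z\prec\!\prec z'$ if $K(t,z)\le K(t,z')$ for all $t$. We use the following standard facts [5, 6, 14].

* The norm of $G$ is monotone for $\prec\!\prec$. We have $\mu(z+z')\prec\!\prec\mu(z)+\mu(z')$ and $\mu(azb)\le\|a\|_\infty\|b\|_\infty\mu(z)$. A linear map $\Theta$ of norm at most $c$ on both $L_1$ and $L_\infty$ satisfies $\Theta z\prec\!\prec cz$.
* $|\tau(w^*z)|\le\int\mu(z)\mu(w)\le\|z\|_F\|w\|_{F'}$, and $F(\mathcal N)^*=F'(\mathcal N)$. The space $(L_1\cap L_\infty)(\mathcal N)$ is dense in $F(\mathcal N)$.
* $K(t,z)=\sup\{|\tau(w^*z)|:\|w\|_\infty\le1,\ \|w\|_1\le t\}$.
* (Hardy's lemma.) If $a,f,h\ge0$ are decreasing and $a\prec\!\prec f$, then $\int ah\le\int fh$.
* $\phi_F(t)\phi_{F'}(t)=t$ and $\mu_t(z)\le K(t,z)/t\le\|z\|_G/\phi_G(t)$. Hence $F\subset L_1$ if $\phi_{F'}$ is bounded, and $F'\subset L_1$ if $\phi_F$ is bounded.
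* A separable $E$ on $(0,1)$ has $\phi_E(0+)=0$. If also $\phi_{E'}(0+)>0$, then $E=L_1$.

Matrices over $\mathcal N$ carry the trace $\mathrm{Tr}\otimes\tau$, rectangular ones being padded with zeros. We put
$$(A^t)_{ji}=A_{ij},\qquad\langle A,B\rangle=\sum_{i,j}\tau(B_{ij}^*A_{ij}),\qquad \operatorname{ptr}Q=\sum_iQ_{ii}.$$
For a finite family $w=(w_\alpha)$ of operators, let
$$\|w\|_{rc}=\max\Big(\Big\|\sum w_\alpha^*w_\alpha\Big\|_\infty,\ \Big\|\sum w_\alpha w_\alpha^*\Big\|_\infty\Big)^{1/2}.$$

**Lemma 1** ([15]; [9, Theorem 3.6]). *There is an absolute constant $C_0$ such that the following hold in every von Neumann algebra.*

*(i) If $\|w\|_{rc}\le1$, there is an algebra-valued function $\Phi(\epsilon)$ with $\|\Phi\|_\infty\le C_0$ and $\mathbb E\,\epsilon_\alpha\Phi=w_\alpha$.*

*(ii) If a matrix $w$ satisfies $\max(\|w\|_\infty,\|w^t\|_\infty,\|w\|_{rc})\le1$, there is $\Phi(\epsilon,\epsilon')$ with $\|\Phi\|_\infty\le C_0$ and $\mathbb E\,\epsilon_\alpha\epsilon'_\beta\Phi=w_{\alpha\beta}$.*

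These are the Hahn–Banach duals of the noncommutative $L_1$ Khintchine inequalities of orders one and two. The contraction principle converts the Steinhaus variables of [9, 15] into signs.

We also use the standard estimate for random sign matrices:
$$\mathbb E\big\|n^{-1/2}(\epsilon_{ir})_{i\le n,\,r\le d}\big\|_\infty\le C\qquad(d\le n).\tag{2}$$

## 3. Extracting tensor multiplicators

Let $m\ge2$ be an integer. We use three definitions.

* A projection $Q\in M_n(\mathcal N)$ is *$m$-thin* if $\operatorname{ptr}Q\le1/m$.
* An *$m$-corner* of a rectangular matrix $A$ is a matrix $PAQ$ or $PA^tQ$, where $P,Q$ are $m$-thin projections.
* A nonzero $x\in\mathbb C^d$ is *$m$-flat* if $\|x\|_\infty\le m^{-1/2}\|x\|_2$.

For $x\in\mathbb C^d$ put
$$A[x]=\sum_{r,i,j}x_r\,\epsilon_{ir}\epsilon'_{jr}\,A_{ij}.$$

**Lemma 2.** *Let $w=PwQ$ be bounded, with $P,Q$ $m$-thin. For scalar matrices $x$ put $W(x)=\sum x_{ij}w_{ij}$. Then*
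$$\|w^t\|_\infty\le\frac{\|w\|_\infty}m,\qquad\|W(x)\|_\infty\le\frac{\|w\|_\infty\|x\|_\infty}m,\qquad\|W(x)\|_1\le\frac{\|w\|_1\,\mathrm{Tr}|x|}m .$$

*Proof.* We have $w_{ij}=\sum_kP_{ik}w_{kj}$, and
$$\sum_{i,k}P_{ik}P_{ik}^*=\operatorname{ptr}P\le\frac1m,\qquad\sum_{k,j}w_{kj}^*w_{kj}=\operatorname{ptr}(w^*w)\le\frac{\|w\|_\infty^2}m.$$
The first bound follows by Cauchy–Schwarz from $\langle w^t\xi,\eta\rangle=\sum_{i,j,k}\langle w_{kj}\xi_i,P_{ik}^*\eta_j\rangle$. For the second, $W(x)$ is the product of the row $(P_{ik})_{i,k}$, the scalar matrix $x\otimes1$, and the column $(w_{kj})_{j,k}$.

For the third it suffices to take $x=\xi\eta^t$ with scalar unit vectors $\xi,\eta$. Then $W(x)=(\xi^tP)w(Q\eta)$, and $\|\xi^tP\|_\infty,\|Q\eta\|_\infty\le m^{-1/2}$ by Cauchy–Schwarz. ∎

**Lemma 3.** *If $Z$ is an $m$-corner of $A$ and $x\in\mathbb C^m$, then $\operatorname{diag}(x)\otimes Z\prec\!\prec C_0^2\,\mathbb E\mu(A[x])$.*

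*Proof.* Since $A^t[x]$ and $A[x]$ have the same law, assume $Z=PAQ$. Let $P^{(i)}$ be the $i$-th column of $P$ and $Q_{(j)}$ the $j$-th row of $Q$. For $r\le m$ put $\gamma_{ir}=e_r\otimes P^{(i)}$ and $\gamma'_{jr}=e_r^t\otimes Q_{(j)}$.

Then $\sum\gamma_{ir}\gamma_{ir}^*=1\otimes P$ and $\sum\gamma_{ir}^*\gamma_{ir}=m\operatorname{ptr}P$. So $\|\gamma\|_{rc}\le1$, and likewise $\|\gamma'\|_{rc}\le1$. Let $\Phi(\epsilon)$ and $\Phi'(\epsilon')$ be given by Lemma 1(i). Then
$$\mathbb E\,\Phi A[x]\Phi'=\sum_{r,i,j}x_r\gamma_{ir}A_{ij}\gamma'_{jr}=\operatorname{diag}(x)\otimes Z.\qquad∎$$

The next proposition says that a pairing is either Hilbertian or detected by corners.

**Proposition 4.** *Let $A,B$ be matrices of the same size, with entries in $F(\mathcal N)$ and $F'(\mathcal N)$ respectively. Let $x,y$ be $m$-flat. Then*
$$|\langle A,B\rangle|\le2C_0^2\,\frac{\mathbb E\|A[x]\|_F\ \mathbb E\|B[y]\|_{F'}}{\|x\|_2\|y\|_2}+8\sup\int\mu(Z)\mu(Z'),$$
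*where $Z$ and $Z'$ range over the $m$-corners of $A$ and $B$ respectively.*

*Proof.* Both sides are continuous in $A$, so assume $A_{ij}\in L_1\cap L_\infty$. Normalize $\|x\|_2=\|y\|_2=1$.

*Step 1: an optimal decomposition.* Consider the norms
$$\rho_1(A)=\|A\|_1,\qquad\rho_3(A)=m^{-1/2}\Big\|\Big(\sum A_{ij}^*A_{ij}\Big)^{1/2}\Big\|_1,$$
$$\rho_2(A)=\|A^t\|_1,\qquad\rho_4(A)=m^{-1/2}\Big\|\Big(\sum A_{ij}A_{ij}^*\Big)^{1/2}\Big\|_1 .$$
Each is a multiple of the $L_1$ norm of a matrix formed from the entries. For $\rho_3$ this matrix is a single column, and for $\rho_4$ a single row.

Choose $A=A^1+A^2+A^3+A^4$ minimizing $\sum_l\rho_l(A^l)$. A minimizer exists: take a weak\* cluster point of a minimizing sequence, with entries in $\mathcal N^*$, and then take normal parts entrywise. The latter operation is contractive on the dual of every matrix algebra over $\mathcal N$.

By Hahn–Banach there is a matrix $u$ with
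$$\|u\|_\infty,\ \|u^t\|_\infty,\ \sqrt m\,\|u\|_{rc}\le1,\qquad\langle A,u\rangle=\sum_l\rho_l(A^l).$$
Necessarily $\langle A^l,u\rangle=\rho_l(A^l)$ for each $l$.

Suppose that $z=v|z|\in L_1$ has left and right supports $P,Q$, and that a contraction $w$ satisfies $\tau(w^*z)=\|z\|_1$. Equality in Cauchy–Schwarz gives $w|z|^{1/2}=v|z|^{1/2}$, so $wQ=v$. Taking adjoints, the same argument gives $Pw=v$. Therefore
$$z=w|z|=|z^*|w,\qquad w^*z=|z|,\qquad zw^*=|z^*|,\qquad Q\le w^*w,\qquad P\le ww^*.\tag{3}$$

Apply this to the four pieces. Let $P_1,Q_1$ be the supports of $A^1$, and let $P_2,Q_2$ be those of $(A^2)^t$. All four are $m$-thin. For example, $\operatorname{ptr}Q_1\le\operatorname{ptr}(u^*u)\le1/m$. Also
$$A^3_{ij}=\sqrt m\,u_{ij}c,\qquad A^4_{ij}=\sqrt m\,c'u_{ij},$$
where $c=(\sum|A^3_{ij}|^2)^{1/2}$ and $c'=(\sum|(A^4_{ij})^*|^2)^{1/2}$. By (3),
$$\sum u_{ij}^*A_{ij}=\operatorname{ptr}|A^1|+\operatorname{ptr}|(A^2)^t|+m^{-1/2}c+\sqrt m\sum u_{ij}^*c'u_{ij}.$$
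All four terms on the right are positive. Together with the analogous formula for $\sum A_{ij}u_{ij}^*$, this gives
$$0\le c\le\sqrt m\sum u_{ij}^*A_{ij},\qquad0\le c'\le\sqrt m\sum A_{ij}u_{ij}^*.\tag{4}$$
These formulas also show that all $A^l$ have bounded entries, since a positive matrix with bounded diagonal is bounded. So each $\langle A^l,B\rangle$ is defined.

*Step 2: the pieces $A^3,A^4$.* Since $x$ is $m$-flat, Lemma 1(ii) applies to the matrix $\sqrt m\,u\otimes\operatorname{diag}(x)$. The resulting $\Phi$ satisfies
$$\mathbb E\,\Phi^*A[x]=\sqrt m\sum u_{ij}^*A_{ij},\qquad\mathbb E\,A[x]\Phi^*=\sqrt m\sum A_{ij}u_{ij}^*.$$
By (4), $\|c\|_F,\|c'\|_F\le C_0\mathbb E\|A[x]\|_F$.

In the same way, using $y$, the operators $d=\sqrt m\sum u_{ij}^*B_{ij}$ and $d'=\sqrt m\sum B_{ij}u_{ij}^*$ have $F'$-norm at most $C_0\mathbb E\|B[y]\|_{F'}$. Now $\langle A^3,B\rangle=\tau(d^*c)$ and $\langle A^4,B\rangle=\tau(d'^*c')$. These two pieces therefore contribute at most the first term in the proposition.

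*Step 3: the pieces $A^1,A^2$.* Write $A^1=v|A^1|$. Since $uQ_1=v$ and $v^*u=Q_1$,
$$v^*(A-A^2)Q_1=|A^1|+\sqrt m\,Q_1(1\otimes c)Q_1+\sqrt m\,v^*(1\otimes c')v\ \ge\ |A^1|.$$
Hence $\mu(A^1)\prec\!\prec\mu(P_1AQ_1)+\mu(P_1A^2Q_1)$.

By Lemma 2, the map $\Theta(Y)=P_1(P_2YQ_2)^tQ_1$ has norm at most $1/m$ on $L_\infty$. Its adjoint has the same form, so $\Theta$ also has norm at most $1/m$ on $L_1$. Since $P_1A^2Q_1=\Theta((A^2)^t)$,
$$\mu(A^1)\prec\!\prec\mu(P_1AQ_1)+\tfrac1m\mu((A^2)^t).$$
Transposing all matrices gives the corresponding estimate for $(A^2)^t$. Adding the two estimates and using $m\ge2$, we obtain
$$\mu(A^1)+\mu((A^2)^t)\prec\!\prec2\mu(P_1AQ_1)+2\mu(P_2A^tQ_2).$$
Finally,
$$|\langle A^1,B\rangle|\le\int\mu(A^1)\mu(P_1BQ_1),\qquad|\langle A^2,B\rangle|\le\int\mu((A^2)^t)\mu(P_2B^tQ_2).$$
By Hardy's lemma, each is at most four times the supremum in the statement. ∎

## 4. Three lemmas on scales

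Intervals $I_j=(\alpha_j,\beta_j)$, with $0<\alpha_j<\beta_j<\infty$ and $j\le N$, are *separated* if, after reordering, $\alpha_j\ge2\sum_{i<j}\beta_i$ for all $j$.

**Lemma 5.** *For separated intervals and $z_j\in G(\mathcal N)$,*
$$\Big\|\sum_j\mu(z_j)\chi_{I_j}\Big\|_G\le\mathbb E\Big\|\sum_j\epsilon_jz_j\Big\|_G.$$

*Proof.* Fix $0<\delta<1$. We construct two orthogonal families of projections $(p_j)$, $(q_j)$ with $\tau(p_j),\tau(q_j)\le\beta_j$. At stage $j$ put
$$z=\Big(1-\sum_{i<j}p_i\Big)z_j\Big(1-\sum_{i<j}q_i\Big).$$
The support of $z_j-z$ has trace at most $\alpha_j$, so $\mu_t(z)\ge\mu_{t+\alpha_j}(z_j)$.

Let $\lambda=\mu_{\beta_j}(z)$. If $\lambda=0$, let $q_j$ be the right support of $z$. Otherwise use atomlessness to choose $q_j$ of trace $\beta_j$ between $\chi_{(\lambda,\infty)}(|z|)$ and $\chi_{(\delta\lambda,\infty)}(|z|)$. Let $p_j$ be the left support of $zq_j$. Then $p_jz_jq_j=zq_j$, and $\mu(zq_j)\ge\delta\mu(z)\chi_{(0,\beta_j)}$.

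Consequently $\delta\|\sum\mu(z_j)\chi_{I_j}\|_G\le\|\sum p_jz_jq_j\|_G$. Moreover,
$$\sum_jp_jz_jq_j=\mathbb E\Big(\sum_j\epsilon_j\epsilon'_jp_j\Big)\Big(\sum_j\epsilon_jz_j\Big)\Big(\sum_j\epsilon'_jq_j\Big),$$
and the outer factors are contractions. Let $\delta\to1$. ∎

For a space $Y=\mathbb C^N$ with an absolute norm and dual $Y'$, put
$$\Delta(Y)=\max_{x,y\ne0}\frac{\|x\|_2\|y\|_2}{\|x\|_Y\|y\|_{Y'}}.$$

**Lemma 6.** *Let $I_1,\dots,I_N$ be disjoint and $f_j,g_j\ge0$. Suppose that for all $\lambda\in\mathbb R_+^N$,*
$$\Big\|\sum\lambda_jf_j\chi_{I_j}\Big\|_F\le M\min(\|\lambda\|_Y,\|\lambda\|_2),\qquad\Big\|\sum\lambda_jg_j\chi_{I_j}\Big\|_{F'}\le M'\min(\|\lambda\|_{Y'},\|\lambda\|_2).$$
*Then $\theta:=\min_j\int_{I_j}f_jg_j\le MM'\Delta(Y)^{-1/2}$.*

*Proof.* Pairing the two sums gives $\theta\|\lambda\|_2^2\le MM'\|\lambda\|_2\min(\|\lambda\|_Y,\|\lambda\|_{Y'})$. Apply this to $|x|$ and $|y|$, and multiply. ∎

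Put $\Omega_D=(0,1/D)\cup(D,\infty)$. Call a sequence $(a_n,b_n)$ of pairs of nonnegative decreasing functions *tight* if the following holds. For every $\varepsilon>0$ there are $D>1$ and nonnegative decreasing $f_n,g_n$, forming bounded sequences in $F$ and $F'$ respectively, such that for all large $n$,
$$a_n\prec\!\prec f_n,\qquad b_n\prec\!\prec g_n,\qquad\int_{\Omega_D}f_ng_n\le\varepsilon.$$

**Lemma 7.** *Let $(a_n,b_n)$ be tight, with $\int a_nb_n\ge\gamma>0$. Then:*

*(i) $\liminf_n\|a_n\|_1>0$.*

*(ii) If $K(1,a_n)\to0$, then $\phi_{F'}$ is bounded and $\inf_{t>0}\liminf_nb_n(t)>0$.*

*The same holds with $(a_n,F)$ and $(b_n,F')$ interchanged.*

*Proof.* Take $\varepsilon=\gamma/2$, and let $n$ be large. Let $M$ bound the norms of $f_n,g_n$, and hence those of $a_n,b_n$. On $[1/D,\infty)$ we have $b_n,g_n\le M_1:=M/\phi_{F'}(1/D)$. Two applications of Hardy's lemma give $\int_0^{1/D}a_nb_n\le\int_0^{1/D}f_ng_n$. Hence
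$$\int_{1/D}^\infty a_nb_n\ge\gamma/2,\tag{5}$$
which proves (i).

For $t>D$, split the integral below at $1/D$ and $t$, and use Hardy's lemma again:
$$\begin{aligned}\gamma\le\int a_ng_n&\le\int_0^{1/D}f_ng_n+M_1K(t,a_n)+\int f_n\min(g_n,g_n(t))\\&\le\int_{\Omega_D}f_ng_n+M_1K(t,a_n)+g_n(t)K(D,f_n)\\&\le\frac\gamma2+M_1tK(1,a_n)+M^2\frac{\phi_{F'}(D)}{\phi_{F'}(t)}.\end{aligned}$$
If $K(1,a_n)\to0$, this bounds $\phi_{F'}(t)$ independently of $t$. Then $\|a_n\|_1\le M_2$ for some $M_2$. Now (5) gives $\gamma/2\le M_1K(t,a_n)+M_2b_n(t)$, which proves (ii). The argument is symmetric in $F$ and $F'$. ∎

## 5. Proof of Theorem B(a)

Assume $E\ne L_2$. Let $T:E(\mathcal R)\to F(\mathcal N)$ be bounded with a bounded left inverse, and let $S:E'(\mathcal R)\to F'(\mathcal N)$ be the adjoint of that inverse. Thus
$$\tau(S(y)^*T(x))=\operatorname{tr}(y^*x),$$
where $\operatorname{tr}$ is the trace of $\mathcal R$. Put $\kappa=\|T\|\|S\|$.

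In this section $k,n,N$ are powers of two, and $M_2\subset M_4\subset\dots\subset\mathcal R$ is the standard tower. For $x\in\mathbb C^N$ put $\tilde x=\sum x_j\chi_{((j-1)/N,\,j/N)}$. Let $Y_N$ be $\mathbb C^N$ with norm $\|\tilde x\|_E/\phi_E(1/N)$. Its dual norm is $\|\tilde y\|_{E'}/\phi_{E'}(1/N)$, and
$$\Delta_N:=\Delta(Y_N)=\max_{x,y}\frac{\|\tilde x\|_{L_2}\|\tilde y\|_{L_2}}{\|\tilde x\|_E\|\tilde y\|_{E'}}.$$
Since $E\ne L_2$, we have $\Delta_N\uparrow\infty$.

**Step 1: multiplicators.** Fix a large $k$, to be specified shortly. For $n\ge2k$ put $m=n/k$, $A_{ij}=T(e_{ij})/n$ and $B_{ij}=S(e_{ij})/n$, where $e_{ij}$ are the matrix units of $M_n$. Then $\langle A,B\rangle=1/n$.

For $x\in\mathbb C^n$ we have $A[x]=T(\Xi\operatorname{diag}(x)H^t)$, where $\Xi,H$ are independent normalized sign matrices. By (2),
$$\mathbb E\|A[x]\|_F\le C\|T\|\|\tilde x\|_E,\qquad\mathbb E\|B[y]\|_{F'}\le C\|S\|\|\tilde y\|_{E'}.\tag{6}$$

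Take vectors attaining $\Delta_k$ and repeat each coordinate $m$ times. The resulting $x,y\in\mathbb C^n$ are $m$-flat, and the first term in Proposition 4 is at most $C\kappa/(n\Delta_k)$. Choose $k$ so that $C\kappa/\Delta_k\le1/2$. Then there are $m$-corners $Z_n$ of $A$ and $Z'_n$ of $B$ with $\int\mu(Z_n)\mu(Z'_n)\ge1/(17n)$. Put
$$a_n(t)=\mu_{t/n}(Z_n),\qquad b_n(t)=\mu_{t/n}(Z_n'),\qquad\text{so that }\int a_nb_n\ge\frac1{17}.$$

The operator $\operatorname{diag}(x)\otimes Z_n$ has the same singular value function as $\tilde x\otimes a_n$. So Lemma 3 and (6) give
$$\|h\otimes a_n\|_F\le C\|T\|\|h\|_E,\qquad\|h\otimes b_n\|_{F'}\le C\|S\|\|h\|_{E'}\tag{7}$$
for every dyadic step function $h$ supported in $(0,1/k)$ and all large $n$.

**Step 2: $(a_n,b_n)$ is tight.** Fix $N$. For $n\ge N$ write $M_n=M_N\otimes M_{n/N}$. Let $U_n$ be uniformly distributed on an orthogonal basis of $M_{n/N}$ consisting of unitaries, such as the tensor products of Pauli matrices. Let $r,s$ be uniform in $\mathbb Z/N$, with all choices independent. Put
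$$X_n=e^{(N)}_{rs}\otimes U_n,\qquad f_n=\mathbb E\mu(TX_n),\qquad g_n=\mathbb E\mu(SX_n).$$
The sequences $(f_n)$ and $(g_n)$ are bounded in $F$ and $F'$.

The matrix $X_n$ is a partial isometry of rank $n/N$, uniformly distributed on an orthogonal basis of $M_n$. So for any linear $V:M_n\to F(\mathcal N)$, with $W$ as in Lemma 2,
$$\mathbb E\,\tau\big(W(X_n)^*V(X_n)\big)=\frac1{nN}\sum_{i,j}\tau\big(w_{ij}^*V(e_{ij})\big).\tag{8}$$

Suppose $Z_n=PAQ$. Then $K(t,Z_n)=\sup|\langle A,w\rangle|$ over all $w=PwQ$ with $\|w\|_\infty\le1$ and $\|w\|_1\le t$. For such $w$, Lemma 2 gives $\|mW(X_n)\|_\infty\le1$ and $\|mW(X_n)\|_1\le tn/N$. By (8) with $V=T$,
$$K(t,Z_n)\le\frac NmK(tn/N,f_n).$$
If $Z_n=PA^tQ$, use $W(X_n^t)$ instead. The same argument applies to $Z_n'$. After rescaling,
$$a_n\prec\!\prec kf_n(\cdot/N),\qquad b_n\prec\!\prec kg_n(\cdot/N).\tag{9}$$

Now take any $n_1,\dots,n_N\ge N$ and any separated $I_1,\dots,I_N$. Both $e^{(N)}_{r+j,s+j}\otimes U_{n_j}$ and $e^{(N)}_{r,s+j}\otimes U_{n_j}$ have the law of $X_{n_j}$. However,
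$$\Big\|\sum_j\epsilon_j\lambda_j\,e^{(N)}_{r+j,s+j}\otimes U_{n_j}\Big\|_E=\phi_E(1/N)\|\lambda\|_{Y_N},$$
$$\Big\|\sum_j\epsilon_j\lambda_j\,e^{(N)}_{r,s+j}\otimes U_{n_j}\Big\|_E=\phi_E(1/N)\|\lambda\|_2.$$
The corresponding identities hold in $E'$.

Apply $T$ or $S$ to the summands, use Lemma 5, and average. This verifies the hypotheses of Lemma 6 for $f_{n_j},g_{n_j}$, with $M=\|T\|\phi_E(1/N)$ and $M'=\|S\|\phi_{E'}(1/N)$. Therefore
$$\min_j\int_{I_j}f_{n_j}g_{n_j}\le\theta_N:=\frac\kappa{N\sqrt{\Delta_N}}.\tag{10}$$

It follows that $\sup_n\int_0^\delta f_ng_n\le\theta_N$ for some $\delta>0$. Otherwise we could successively choose $N$ separated intervals, closer and closer to $0$, violating (10). The same argument works at infinity. Hence, for large $D$ and all $n$,
$$\int_{\Omega_D}k^2f_n(t/N)g_n(t/N)\,dt\le2k^2N\theta_N=2k^2\kappa\,\Delta_N^{-1/2}.$$
Since $k$ is fixed and $N$ is arbitrary, this and (9) prove tightness.

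**Step 3: comparison of the norms.** Pass to a subsequence along which $K(1,a_n)$ and $K(1,b_n)$ converge.

Suppose $K(1,b_n)\to0$. By Lemma 7 there is $\delta>0$ such that, for each $t$, we have $a_n(t)\ge\delta$ for large $n$. Take $h=\chi_{(0,1/N)}$ in (7), with $N\ge k$. Then $\delta\phi_F(1)\le C\|T\|\phi_E(1/N)$ for all such $N$, contradicting $\phi_E(0+)=0$.

So $\lim K(1,b_n)>0$. By (7) and (1), applied to $F'$, we get $\|h\|_{F'}\lesssim\|h\|_{E'}$ for dyadic step functions supported in $(0,1/k)$. Splitting into $k$ pieces extends this to all dyadic step functions on $(0,1)$. By duality, $\|h\|_E\lesssim\|h\|_F$.

If also $\lim K(1,a_n)>0$, then likewise $\|h\|_F\lesssim\|h\|_E$, and $E=F_0$ by density.

**Step 4: the remaining case.** Suppose $K(1,a_n)\to0$. By Lemma 7, $\phi_{F'}$ is bounded, so $F\subset L_1$ and $1\in F'$. The argument of Step 3 gives $\phi_{E'}(0+)>0$, so $E=L_1$. We may give $E$ the $L_1$ norm.

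If $\phi_{F'}(0+)>0$, then $F_0=L_1=E$ and we are done. So assume $\phi_{F'}(0+)=0$. We show that $\|a_n\|_1\to0$, contradicting Lemma 7(i).

Given $\varepsilon>0$, there is a projection $p$ of finite trace such that
$$\|p^\perp T(x)p^\perp\|_1\le\varepsilon\|x\|_\infty\qquad(x\in\mathcal R).$$
Indeed, otherwise we could inductively find contractions $x_j$ and orthogonal finite-trace projections $p_j$ with $\|p_jT(x_j)p_j\|_1>\varepsilon$. This would give, for every $J$,
$$J\varepsilon\le\mathbb E\Big\|T\sum_{j\le J}\epsilon_jx_j\Big\|_1\lesssim\mathbb E\Big\|\sum_{j\le J}\epsilon_jx_j\Big\|_2\le\sqrt J,$$
which is impossible.

Assume $Z_n=PAQ$. In the transposed case, replace $T(x)$ by $T(x^t)$ on $M_n$. Then
$$\|a_n\|_1=n\|Z_n\|_1=\sup\Big\{\Big|\sum\tau(w_{ij}^*Te_{ij})\Big|:\ w=PwQ,\ \|w\|_\infty\le1\Big\}.$$
By (8) with $N=1$ and Lemma 2, the map $V=p^\perp T(\cdot)p^\perp$ contributes at most $n\varepsilon/m=k\varepsilon$ to this sum.

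The remainder is $\sum\tau(z_{ij}^*Te_{ij})$, where $z_{ij}=pw_{ij}+p^\perp w_{ij}p$. Lemma 2 and the bound $\|w\|_{rc}^2\le1/m$ give
$$\|z_{ij}\|_\infty\le2/m,\qquad\sum\|z_{ij}\|_2^2\le2\tau(p)/m.$$
For any $\delta>0$ we have $\mu(z)\le\|z\|_\infty\chi_{(0,\delta)}+\delta^{-1/2}\|z\|_2$. Since $\|Te_{ij}\|_F\le\|T\|/n$, the remainder is at most
$$\frac{\|T\|}n\sum\|z_{ij}\|_{F'}\le\|T\|\Big(2k\,\phi_{F'}(\delta)+\|1\|_{F'}\sqrt{\frac{2\tau(p)}{\delta m}}\Big).$$
Let $n\to\infty$, then $\delta\to0$, then $\varepsilon\to0$. This gives $\|a_n\|_1\to0$. ∎

## 6. Proof of Theorem B(b)

Assume $E\ne\ell_2$ and $\|e_1\|_E=1$. Define $T:C_E\to F(\mathcal N)$, $S$ and $\kappa$ as before. Now let $\Delta_N=\Delta(\mathbb C^N,\|\cdot\|_E)$. Again $\Delta_N\uparrow\infty$.

Choose disjoint sets $J_r\subset\mathbb N$ with $|J_r|=r$. Let $\xi_r,\eta_s$ be independent random unit vectors supported on $J_r,J_s$, with independent entries $\pm r^{-1/2}$ and $\pm s^{-1/2}$ respectively. Put
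$$f_{rs}=\mathbb E\mu(T(\xi_r\eta_s^t)),\qquad g_{rs}=\mathbb E\mu(S(\xi_r\eta_s^t)),\qquad d\nu_{rs}=f_{rs}g_{rs}\,dt.$$
The $\nu_{rs}$ are measures of mass at most $\kappa$ on the compact space $[0,\infty]$.

**Step 1: no mass escapes.** Fix $r\ge N$, distinct $s_1,\dots,s_N$, and separated intervals $I_j$. The operator $\sum\epsilon_j\lambda_j\xi_r\eta_{s_j}^t$ has rank at most one, so its norm is $\|\lambda\|_2$ for both $E$ and $E'$. If we instead use independent copies of $\xi_r$ in the summands, then by (2) its expected norms are at most $C\|\lambda\|_E$ and $C\|\lambda\|_{E'}$.

Each summand has the same law in the two models. So Lemmas 5 and 6 give
$$\min_j\nu_{rs_j}(I_j)\le\theta_N:=C\kappa\Delta_N^{-1/2}.\tag{11}$$
Symmetrically, for $s\ge N$ and distinct $r_1,\dots,r_N$,
$$\min_j\nu_{r_js}(I_j)\le\theta_N.\tag{12}$$

By a diagonal argument, restrict $r,s$ to an infinite set along which the weak\* limits $\nu_r=\lim_s\nu_{rs}$ and $\nu=\lim_r\nu_r$ exist.

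For $r\ge N$ we have $\nu_r\{0\}\le\theta_N$. Otherwise, for each $\delta>0$ and all large $s$, there would be $\alpha>0$ with $\nu_{rs}((\alpha,\delta))>\theta_N$. Successive choices would then contradict (11).

Next suppose $\nu\{0\}>2\theta_N$. For each $\delta>0$ and all large $r$, there is then $\alpha>0$ with $\nu_r((\alpha,\delta))>\theta_N$. So we can choose distinct $r_j$ and separated $I_j$ with $\nu_{r_j}(I_j)>\theta_N$. The intervals are open, so for large $s$ we have $\nu_{r_js}(I_j)>\theta_N$ for every $j$. This contradicts (12).

Letting $N\to\infty$ gives $\nu\{0\}=0$. In the same way $\nu\{\infty\}=0$.

**Step 2: multiplicators.** Given $m\ge2$, repeat each coordinate of a pair attaining $\Delta_k$ exactly $m$ times. This gives $m$-flat $x,y\in\mathbb C^{km}$ with
$$\frac{\|x\|_E\|y\|_{E'}}{\|x\|_2\|y\|_2}\le\frac m{\Delta_k}.$$
Take $k=k(m)$ large. Choose $r_m,s_m\ge km$ so that $\nu_{r_ms_m}\to\nu$. For $i\in J_{r_m}$ and $j\in J_{s_m}$ put
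$$A_{ij}=(r_ms_m)^{-1/2}Te_{ij},\qquad B_{ij}=(r_ms_m)^{-1/2}Se_{ij}.$$
Then $\langle A,B\rangle=1$. By (2), $\mathbb E\|A[z]\|_F\le C\|T\|\|z\|_E$ and $\mathbb E\|B[z]\|_{F'}\le C\|S\|\|z\|_{E'}$ for $z\in\mathbb C^{km}$.

If $k(m)$ is large enough, the first term in Proposition 4 is at most $1/2$. We obtain $m$-corners of $A$ and $B$ whose singular value functions $a_m,b_m$ satisfy $\int a_mb_m\ge1/17$. By Lemma 3,
$$\|z\otimes a_m\|_F\le C\|T\|\|z\|_E,\qquad\|z\otimes b_m\|_{F'}\le C\|S\|\|z\|_{E'}\qquad(z\in\mathbb C^m).\tag{13}$$
Lemma 3, applied to $e_1$, also gives $a_m\prec\!\prec C_0^2f_{r_ms_m}$ and $b_m\prec\!\prec C_0^2g_{r_ms_m}$. Since $\nu\{0,\infty\}=0$, the sequence $(a_m,b_m)$ is tight.

**Step 3: conclusion.** If $\limsup K(1,a_m)>0$, then (1) and (13) give $\|z\|_{F_d}\lesssim\|z\|_E$ for finitely supported $z$. Otherwise Lemma 7 gives $F\subset L_1$ and $\liminf\|a_m\|_1>0$. Since $\|z\otimes a_m\|_1=\|z\|_1\|a_m\|_1$, we again obtain
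$$\|z\|_{F_d}\lesssim\|z\|_1\lesssim\|z\|_E.$$
The same argument gives $\|z\|_{(F')_d}\lesssim\|z\|_{E'}$. By duality and density, $E=F_d$.

Finally let $\tau(1)<\infty$. Then $F(\mathcal N)$ depends, up to equivalence of norms, only on $F_0$. Every separable symmetric space $F_0$ on $(0,1)$ has the following two separable extensions to $(0,\infty)$:

* the space normed by $\|\mu(f)\chi_{(0,1)}\|_{F_0}+\|f\|_1$, whose sequence space is $\ell_1$;
* the space of $f$ with $\mu_t(f)\to0$ as $t\to\infty$, normed by $\|\mu(f)\chi_{(0,1)}\|_{F_0}$, whose sequence space is $c_0$.

So $E\ne\ell_2$ would force both $E=\ell_1$ and $E=c_0$, which is absurd. ∎

## 7. Proof of Theorem A

By repeated halving of projections, a type II$_1$ algebra contains a unital copy of $\mathcal R$. A type II$_\infty$ algebra contains a copy of $\mathcal R$ whose unit has trace one. It also contains a copy of $B(\ell_2)$ whose minimal projections have trace one.

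Using compressions and trace-preserving conditional expectations, $E_0(\mathcal R)$ is complemented in $E(\mathcal M)$. In the II$_\infty$ case, so is $C_{E_d}$. The same holds for $F(\mathcal N)$. Spaces on $(0,1)$ are extended to $(0,\infty)$ as at the end of §6.

Theorem B(a), applied in both directions, gives $E_0\in\{L_2,F_0\}$ and $F_0\in\{L_2,E_0\}$. Hence $E_0=F_0$ in all cases. This settles the case of two II$_1$ algebras.

If both algebras are of type II$_\infty$, Theorem B(b) similarly gives $E_d=F_d$. In the mixed case it gives $F_d=\ell_2$. Both remaining conclusions follow from
$$\|f\|_F\approx\|\mu(f)\chi_{(0,1)}\|_{F_0}+\|(\mu_j(f))_{j\ge1}\|_{F_d}.\qquad∎$$

## 8. Proof of Theorem C

For $\omega\in\{\frac13,\frac23\}^{\mathbb N}$ put $\varphi_\omega(t)=2^{-(\omega_1+\dots+\omega_j)}$ on $(2^{-j-1},2^{-j}]$, $j\ge0$. Let $E_\omega$ be the Marcinkiewicz space with norm
$$\|x\|_\omega=\sup_{j\ge0}\varphi_\omega(2^{-j})\,2^jK(2^{-j},x).$$
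It has the Fatou property. Summing a geometric series shows that $\|x\|_\omega\approx\sup_t\varphi_\omega(t)\mu_t(x)$. So $E_\omega$ is nonseparable, and $E_\omega\subset L_{4/3}$.

Suppose that $\omega$ contains every finite word, and let $\omega'$ be arbitrary. We claim that $E_{\omega'}(\mathcal R)$ embeds complementably in $E_\omega(\mathcal R\bar\otimes\mathcal R)\simeq E_\omega(\mathcal R)$.

Choose $j_l\ge1$ with $j_{l+1}>j_l+l$ and $\omega_{j_l+i}=\omega'_i$ for $1\le i\le l$. With $s_l=2^{-j_l}$,
$$\varphi_\omega(s_lt)=\varphi_\omega(s_l)\varphi_{\omega'}(t)\qquad(2^{-l}\le t\le1).\tag{14}$$
Let $p_l\in\mathcal R$ be orthogonal projections of trace $s_l$. Let $\mathcal E_l$ be the conditional expectation onto $M_{2^l}$. Define
$$Tx=\sum_l\frac{\mathcal E_lx\otimes p_l}{\varphi_\omega(s_l)},\qquad\Pi_lz=\frac{\varphi_\omega(s_l)}{s_l}(\mathcal E_l\otimes\operatorname{tr})\big(z(1\otimes p_l)\big).$$

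Let $\|x\|_{\omega'}\le1$. Then $\mu_t(\mathcal E_lx)\le C/\varphi_{\omega'}(\max(t,2^{-l}))$. By (14), the singular value function of the $l$-th summand of $Tx$ is at most $C/\varphi_\omega(t+2^{-l}s_l)$ for $t<s_l$, and vanishes afterwards. The intervals $(2^{-l}s_l,\,2^{-l}s_l+s_l)$ are disjoint subsets of $(0,1)$. Hence $\mu(Tx)\le C/\varphi_\omega$, and $T$ is bounded.

By interpolation, $K(t,\Pi_lz)\le\varphi_\omega(s_l)s_l^{-1}K(ts_l,z)$. For elements of $M_{2^l}$, the supremum defining the norm is attained at some $j\le l$. So (14) gives $\|\Pi_lz\|_{\omega'}\le\|z\|_\omega$.

The unit ball of $E_{\omega'}(\mathcal R)$ is bounded, closed and convex in the reflexive space $L_{4/3}(\mathcal R)$. Thus the weak limit of $\Pi_lz$ along a fixed free ultrafilter defines a linear contraction $\Pi$ into $E_{\omega'}(\mathcal R)$. Since $\Pi_lTx=\mathcal E_lx\to x$ in $L_{4/3}$, we have $\Pi T=\mathrm{id}$. This proves the claim.

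Every space $X=E(\mathcal R)$ is isomorphic to its square. Indeed, $\mathcal R\cong M_2(\mathcal R)\cong M_3(\mathcal R)$ gives $X\simeq X^4\simeq X^9$. Therefore
$$X\simeq X^4\simeq X^7\simeq X^{10}=X\oplus X^9\simeq X^2.$$

Now take $\omega'=1-\omega$, which also contains every finite word. Pełczyński's decomposition method gives $E_\omega(\mathcal R)\simeq E_{\omega'}(\mathcal R)$. Since $\omega$ has arbitrarily long constant runs, $\log(\varphi_\omega/\varphi_{\omega'})$ is unbounded. The fundamental functions are therefore inequivalent, and $E_\omega\ne E_{\omega'}$. ∎

## References

1. J. Arazy, *Basic sequences, embeddings, and the uniqueness of the symmetric structure in unitary matrix spaces*, J. Funct. Anal. 40 (1981), 302–340.
2. S. V. Astashkin, *Tensor product in symmetric function spaces*, arXiv, December 1998.
3. L. Cadilhac, *Noncommutative Khintchine inequalities in interpolation spaces of $L_p$-spaces*, arXiv:1809.06091.
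4. L. Cadilhac and É. Ricard, *Sums of free variables in fully symmetric spaces*, arXiv:1911.06180.
5. P. Dodds, B. de Pagter and F. Sukochev, *Noncommutative Integration and Operator Theory*, Birkhäuser, 2023.
6. T. Fack and H. Kosaki, *Generalized s-numbers of τ-measurable operators*, Pacific J. Math. 123 (1986), 269–300.
7. K. Fang, T. Guo, J. Huang and F. Sukochev, *Isometric structure in noncommutative symmetric spaces*, arXiv:2512.20972.
8. T. Guo and J. Huang, *On Pełczyński's problem concerning the uniqueness of symmetric structure*, arXiv:2610.09923.
9. U. Haagerup and G. Pisier, *Bounded linear operators between C\*-algebras*, Duke Math. J. 71 (1993), 889–925.
10. U. Haagerup, H. Rosenthal and F. Sukochev, *Banach embedding properties of non-commutative $L^p$-spaces*, Mem. Amer. Math. Soc. 163 (2003).
11. J. Huang and F. Sukochev, *Hermitian operators and isometries on symmetric operator spaces*, J. Eur. Math. Soc. (2024); arXiv:2101.03667.
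12. J. Huang, F. Sukochev and D. Zanin, *Isomorphisms between symmetric spaces over infinite and finite von Neumann algebras*, arXiv:2608.18460.
13. W. B. Johnson, B. Maurey, G. Schechtman and L. Tzafriri, *Symmetric structures in Banach spaces*, Mem. Amer. Math. Soc., no. 217 (1979).
14. S. G. Krein, Yu. I. Petunin and E. M. Semenov, *Interpolation of Linear Operators*, Amer. Math. Soc., 1982.
15. F. Lust-Piquard and G. Pisier, *Non commutative Khintchine and Paley inequalities*, Ark. Mat. 29 (1991), 241–260.
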